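\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\title[Corruption tolerance and Ihara's constant]
{The corruption tolerance of strongly multiplicative secret sharing over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\Gt}{\widetilde{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\subjclass[2020]{94A62, 94B27, 14G15, 14N05, 11G20}

\begin{document}

\begin{abstract}
An ideal linear secret sharing scheme with strong multiplication tolerates at most
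$(n-1)/3$ corrupted players out of $n$. Let $\widehat\tau(q)$ be the fraction of this bound
that can be reached over $\F_q$ when $n$ tends to infinity. Chen and Cramer obtained
$\widehat\tau(q)\geq 1-4/A(q)$ from curves with many points, where $A(q)$ is Ihara's constant,
while the known upper bounds have the form $1-\Theta(1/q)$. We prove that
$\widehat\tau(q)\leq 1-1/A(q)$ for all sufficiently large $q$. This determines the order of
magnitude of $1-\widehat\tau(q)$, which is $q^{-1/2}$ for square $q$. The bound follows from a
converse of the Chen--Cramer construction: if the tolerance of a scheme is close enough to
$n/3$ then, after deleting a few players, the scheme is a subcode of an algebraic geometry code
on a curve of small genus.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the number of corrupted players that a strongly multiplicative
secret sharing scheme can tolerate, when the field is fixed and the number $n$ of players grows.
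In an ideal linear scheme over $\F_q$, the secret and the $n$ shares are the coordinates of a word
of a linear code. The scheme is \emph{$t$-strongly multiplicative} if any $t$ shares say nothing
about the secret, and the product of two secrets is a linear function of the products of the
shares of any $n-t$ players.

This property was isolated by Cramer, Damg{\aa}rd and Maurer \cite{CDM} as the one that makes
multiparty computation secure against active adversaries, in the manner of \cite{BGW}.
It forces $n\geq 3t+1$. Shamir's scheme \cite{Shamir} attains equality, but it needs $n\leq q$.
In 2006, Chen and Cramer \cite{CC} replaced the projective line by curves with many rational
points, and obtained schemes over a fixed field in which $t$ is proportional to $n$.
Cascudo, Chen, Cramer and Xing \cite{CCCX} then introduced the \emph{asymptotic optimal corruption
tolerance} $\widehat\tau(q)$, the upper limit of $3t/(n-1)$ over all such schemes, and proved that
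it is positive for every $q$. We refer to \cite{CDN} for the theory and its applications.
In terms of Ihara's constant $A(q)$, the construction of \cite{CC} gives
$\widehat\tau(q)\geq 1-4/A(q)$, and $A(q)=\sqrt q-1$ when $q$ is a square.

These results leave two questions open. The first is how fast $\widehat\tau(q)$ tends to $1$.
Cascudo, Cramer and Xing \cite{CCX} proved that $\widehat\tau(q)<1$, with a bound of the form
$1-\Theta(1/q)$. Their proof estimates the gap between the privacy and reconstruction thresholds
of an arbitrary scheme, and the later estimates of this gap in \cite{BGK,CGR} have the same order
for ideal schemes. Thus, even for square $q$, the order of $1-\widehat\tau(q)$ was only known to lie
between $1/q$ and $1/\sqrt q$. The second question is whether curves with many points are needed
to get a tolerance close to $n/3$, or whether some other construction could do better.

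Our goal is to answer both. We prove in Theorem \ref{thm:tau} that
\begin{equation}\label{eq:main}
\frac1{A(q)}\;\leq\;1-\widehat\tau(q)\;\leq\;\frac4{A(q)}
\end{equation}
for every prime power $q$ larger than an absolute constant. In particular, to tolerate
$(1-\eta)n/3$ corruptions among arbitrarily many players, an ideal linear scheme needs
$2\log_2(1/\eta)-O(1)$ bits per share. This is twice the previous lower bound, and it is sharp up to
the additive constant. We do not determine the exact value of $\widehat\tau(q)$ within the factor $4$
of \eqref{eq:main}, and we have not tried to compute the absolute constants.

The new inequality in \eqref{eq:main} comes from a description of the schemes themselves.
Write $n=3t+1+g$, and assume that $g+1$ is at most a small fixed multiple of $t$. We show in
Theorem \ref{thm:structure} that there is a curve over $\F_q$, of genus $\gamma\leq g$, such that all but
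at most $15(g-\gamma)$ of the shares are obtained by evaluating a section of a line bundle at distinct
rational points. The number of players is then limited by the number of points of the curve.

For $g=0$ the scheme is Shamir's, as follows from the work of Mirandola and Z\'emor \cite{MZ}.
In geometric terms this is Castelnuovo's Lemma: sufficiently many points in linear general position
that impose the least possible number of conditions on quadrics lie on a rational normal curve.
The next few values of the number of conditions are treated in \cite{EH,Petrakiev}, under stronger
position hypotheses. Li and Yuan \cite{LY} recently settled the first value above the minimum for
arbitrary MDS codes, in all characteristics. In another direction, Bachoc, Couvreur and Z\'emor
\cite{BCZ,CZ} proved analogues of Freiman's theorem for subspaces of a function field.

We cannot apply these results directly. For \eqref{eq:main} the excess $g$ must be allowed to grow linearly
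with $n$, no function field is given in advance, and the definition of a scheme contains no hypothesis
of general position. We show that strong multiplication forces general position up to an error $O(g)$.
We then find a large space of functions whose only poles are at given coordinates, and let it act by
commuting matrices over a polynomial ring. The curve is a component of the spectrum of these matrices.

The paper is organized as follows. Section \ref{sec:prelim} collects facts on products of spaces of
functions and on linear series. Section \ref{sec:CC} recalls the definitions and the construction of
Chen and Cramer. In Section \ref{sec:curve} we produce a curve from a finite set whose Hilbert function
grows slowly, and in Section \ref{sec:cast} we deduce a version of Castelnuovo's Lemma with a linear error.
The application to secret sharing is in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

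\subsection{Notation}
Let $F$ be an algebraically closed field and let $Z$ be a finite set. We regard $F^Z$ as the algebra of
functions on $Z$. The \emph{weight} of a function is the cardinality of its support.
For subspaces $X,Y$, we write $XY$ for the span of the products $xy$, and $X^j$ for the $j$-fold product.
For $S\subset Z$, we let $X(-S)$ be the subspace of functions in $X$ that vanish on $S$. Its codimension
is the \emph{rank} of $S$ for $X$, and $S$ is \emph{independent} if its rank is $|S|$.

The common zeros of $X$ are its \emph{base points}. A general element of $X$ vanishes only at the base points.
In particular, a space without base points is spanned by units of $F^Z$.

\begin{defn}
A subspace $X\subset F^Z$ has \emph{defect at most $e$} if each of its nonzero elements has at most
$\dim X-1+e$ zeros.
\end{defn}

\begin{rem}\label{rem:defect}
If $X$ has defect at most $e$, then a nonzero subspace of codimension $j$ in $X$ has at most $j+e$ base points.
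Indeed, it contains a nonzero element with $\dim X-j-1$ further zeros. It follows that every set $S$ has rank
at least $\min\{\dim X,|S|-e\}$.
\end{rem}

\subsection{Products of spaces of functions}
We need three known facts. The first is Hopf's lemma. It holds because the kernel of $X\otimes Y\to XY$
defines a linear space disjoint from the Segre variety.

\begin{lemma}[Hopf]\label{lem:hopf}
If $X,Y\neq0$ and $xy\neq0$ for all nonzero $x\in X$ and $y\in Y$, then $\dim XY\geq\dim X+\dim Y-1$.
\end{lemma}

\begin{lemma}[Flanders \cite{Flanders}]\label{lem:flanders}
Let $\mu_1$ have maximal rank in a linear space of linear maps between two finite-dimensional
$F$-vector spaces. Then every map in the space sends $\ker\mu_1$ into the image of $\mu_1$.
\end{lemma}

The third is the linear form of Pl\"unnecke's inequality. We include the argument of Petridis \cite{Petridis};
see also \cite{Lecouvey}.

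\begin{lemma}\label{lem:petridis}
Let $U,B\subset F^Z$ be nonzero, with $U$ free of base points. Let $X$ minimize $\kappa=\dim UX/\dim X$ among the
nonzero subspaces of $B$. Then $\dim U^jX\leq\kappa^j\dim X$ for all $j\geq 0$.
\end{lemma}
\begin{proof}
The function $\Phi(Y)=\dim UY-\kappa\dim Y$ is submodular and invariant under multiplication by units.
It vanishes at $X$ and is nonnegative on the subspaces of $X$. Hence, for every unit $u$,
$$\Phi(Y+uX)\leq\Phi(Y)+\Phi(uX)-\Phi(Y\cap uX)\leq\Phi(Y).$$
Since $U^j$ is spanned by units, we get $\Phi(U^jX)\leq0$, and the claim follows by induction.
\end{proof}

\subsection{Linear series}
Let $\Gamma$ be a smooth irreducible projective curve of genus $\gamma$ over $F$, and let $\Lc$ be a line bundle
of degree $\delta$. For a nonzero subspace $V'\subset H^0(\Lc)$, we let $\deg V'$ be $\delta$ minus the degree
of the base divisor of $V'$. In this subsection $V\subset H^0(\Lc)$ is a subspace without base points.

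The next lemma is Castelnuovo's hyperplane section argument, in a form valid in every characteristic.

\begin{lemma}\label{lem:section}
If $V'\subset V$ and $\dim V'+\dim V\geq\delta+3$, then
$$\dim V'V\geq\dim V+\deg V'.$$
\end{lemma}
\begin{proof}
Let $\Delta$ be the base divisor of $V'$ and put $\delta'=\deg V'$. Note that $\dim V'\geq2$.
Extend scalars to the function field $\Omega$ of $\Pj(V')$, let $v$ be the generic element of $V'$, and let $P$
be its divisor as a section of $\Lc(-\Delta)$. The incidence variety in $\Gamma\times\Pj(V')$ is a projective bundle
over $\Gamma$, so it is integral. Hence $P$ is the spectrum of a field $\Omega'$ of degree $\delta'$ over $\Omega$.

Trivialize $\Lc(-\Delta)$ and $\Lc$ on $P$. The image of $V'$ in $\Omega'$ has dimension $\dim V'-1$, and that of $V$
has dimension at least $\dim V-(\delta-\delta'+1)$. The sum of these numbers exceeds $\delta'$.
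For a nonzero linear form $\lambda$ on $\Omega'$ the pairing $\lambda(xy)$ is nondegenerate, so it cannot vanish on
the two images. Thus $V'V$ maps onto $\Omega'$, and the kernel contains $vV$.
\end{proof}

We also need to recognize the linear forms on $V$ that are evaluations at points.
Given a finite family $(\psi_y)_{y\in Y}$ of linear forms on $V$ and $S\subset Y$, we write $V(-S)$ for the common kernel
of the $\psi_y$ with $y\in S$, and $\rho(S)$ for its codimension.

\begin{lemma}\label{lem:points}
Let $\epsilon\geq0$ be an integer such that:
\begin{enumerate}[(i)]
\item $\dim V\geq\delta+1-\gamma-\epsilon$ and $\dim V>\gamma+7\epsilon+2$;
\item $\deg V(-S)\leq\delta-|S|+\epsilon$ whenever $|S|\leq7\epsilon+2$.
\end{enumerate}
Then $\rho(S)\geq|S|-2\epsilon$ whenever $|S|\leq7\epsilon+2$. Moreover, after deleting at most $12\epsilon$ indices,
the $\psi_y$ are nonzero multiples of the evaluations at distinct points of $\Gamma$.
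\end{lemma}
\begin{proof}
All sets $S$ below have at most $7\epsilon+2$ elements. Let $\Delta(S)$ be the base divisor of $V(-S)$.
The bundle $\Lc(-\Delta(S))$ has more than $\gamma$ independent sections, so it is nonspecial.
Riemann--Roch and the hypotheses give
\begin{equation}\label{eq:Delta}
|S|-\epsilon\leq\deg\Delta(S)\leq\rho(S)+\epsilon,
\end{equation}
which proves the first claim. If $\Delta(\{y\})$ contains a point $P$, then $\ker\psi_y$ is the hyperplane of sections
vanishing at $P$, so $\psi_y$ is a nonzero multiple of the evaluation at $P$. We delete three kinds of indices.

First consider those with $\Delta(\{y\})=0$. Let $S$ be a set of $s$ such indices with $\rho(S)=s$.
For $S',S''\subset S$ we have $V(-S')+V(-S'')=V(-(S'\cap S''))$, so $\Delta(S'\cap S'')$ is the minimum of
$\Delta(S')$ and $\Delta(S'')$. Hence, for each pair $(P,j)$ with $j\geq1$ and $jP\leq\Delta(S)$, there is a least subset
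$S'$ such that $jP\leq\Delta(S')$, and it has at least two elements. Averaging $\deg\Delta(S')$ over all $S'\subset S$ gives
$$\frac s2-\epsilon\leq\frac{\deg\Delta(S)}4\leq\frac{s+\epsilon}4,$$
so $s\leq5\epsilon$. By the first claim there are at most $7\epsilon$ indices of this kind.

Next consider those with $\deg\Delta(\{y\})\geq2$. For $s$ linearly independent forms these divisors have disjoint supports,
so $2s\leq s+\epsilon$ by \eqref{eq:Delta}. Hence there are at most $3\epsilon$ such indices.

For the remaining indices $\Delta(\{y\})$ is a single point, and we keep one index for each point that occurs.
This deletes at most $2\epsilon$ indices. Otherwise $2\epsilon+1$ of them, together with the indices kept for the same
points, would contradict the first claim.
\end{proof}

\section{The Chen--Cramer bound for strongly multiplicative schemes}\label{sec:CC}

We use the description of ideal linear schemes by codes, as in \cite{CCCX}. Let $Z=\{0,1,\dots,n\}$.
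The coordinate $0$ carries the secret, and the other elements of $Z$ are the \emph{players}.

\begin{defn}
Let $0\leq t\leq n$. A linear code $C\subset\F_q^Z$ is \emph{$t$-private} if, for every set $S$ of at most $t$ players,
some word of $C$ vanishes on $S$ and not at $0$. It is \emph{$t$-strongly multiplicative} if, in addition,
every word of $C^2$ that vanishes at $n-t$ players also vanishes at $0$.
\end{defn}

Both conditions are statements about ranks of sets of coordinates, so they are preserved by extension of the field.
The second one says that the dual code $(C^2)^\perp$ is $t$-private. A product of two words can vanish at any $2t$
players and not at $0$, so the \emph{gap}
$$g=n-3t-1$$
is nonnegative. Note that $t$-privacy does not require any $t$ shares to be independent.

\begin{defn}
Let $t_q(n)$ be the largest $t$ for which a $t$-strongly multiplicative code with $n$ players exists over $\F_q$.
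The \emph{asymptotic optimal corruption tolerance} is
$$\widehat\tau(q)=\limsup_{n\to\infty}\frac{3t_q(n)}{n-1}.$$
\end{defn}

Let $N_q(\gamma)$ be the maximal number of rational points of a smooth, projective, geometrically irreducible curve of
genus $\gamma$ over $\F_q$, and let $A(q)=\limsup_{\gamma\to\infty}N_q(\gamma)/\gamma$.

\begin{rem}\label{rem:ihara}
Weil's bound says that $N_q(\gamma)\leq q+1+2\gamma\sqrt q$. One has $A(q)\leq\sqrt q-1$ by \cite{DV}, with equality for
square $q$ by \cite{Ihara}. Serre proved that $A(q)$ is at least an absolute positive constant times $\log q$;
see \cite{Serre}. In particular $A(q)\to\infty$.
\end{rem}

\begin{prop}[Chen and Cramer \cite{CC}]\label{prop:CC}
If $3t+1+4\gamma\leq n<N_q(\gamma)$, then there is a $t$-strongly multiplicative code with $n$ players over $\F_q$.
Consequently $\widehat\tau(q)\geq1-4/A(q)$.
\end{prop}
\begin{proof}
Evaluate the sections of a line bundle $\Lc$ of degree $t+2\gamma$ at $n+1$ rational points. Privacy holds because a line
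bundle of degree at least $2\gamma$ has no base points. A nonzero section of $\Lc^2$ has at most $2t+4\gamma<n-t$ zeros.
\end{proof}

\section{Slow growth and the existence of a curve}\label{sec:curve}

A space $U\subset F^Z$ without base points maps $Z$ to a projective space, and $j\mapsto\dim U^j$ is the Hilbert function of
the image. We show that if this function is close to that of a rational normal curve up to degree $4$, then most of $Z$
comes from a curve. Here and below, the constants implied by $O(\cdot)$ are absolute.

Throughout this section $e\geq1$ and $\ell\geq k$ are integers, and $U\subset F^Z$ is a subspace of dimension $k$ without
base points such that:
\begin{enumerate}[(i)]
\item $U$ has defect at most $e$;
\item $\dim U^j\leq jk+e$ for $1\leq j\leq4$;
\item every nonzero element of $U^j$, for $1\leq j\leq4$, has at most $\ell$ zeros;
\item $k/e$ and $|Z|/\ell$ are larger than a suitable absolute constant.
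\end{enumerate}
By (iii) and (iv), a product of two nonzero elements of these spaces is nonzero, even after deleting $O(\ell)$ points.
So Lemma \ref{lem:hopf} applies to their subspaces. We put $T=U^2$, and note that $2k-1\leq\dim T\leq2k+e$.

\begin{lemma}\label{lem:D}
There is a set $D\subset Z$, independent for $T$, with $|D|\geq 2k-O(e)$, such that $V=T(-D)$ is nonzero and $VT=T^2(-D)$.
\end{lemma}
\begin{proof}
For an independent set $D$, consider the linear forms on $T^2$ that vanish on $T(-D)T$. They define symmetric bilinear forms
on $T/T(-D)=F^D$, that is, symmetric matrices indexed by $D$. All diagonal matrices occur, as combinations of evaluations.
Let $Q(D)$ be the subspace of those with zero diagonal. We need $Q(D)=0$.

Start with $|D|=\dim T-1$. Then $\dim T(-D)T=\dim T$, so
$$\dim Q(D)=\dim T^2-\dim T-|D|=O(e).$$
If $Q(D)\neq0$, choose $z\in D$ such that the row $z$ is nonzero in some element of $Q(D)$. Then $Q(D\setminus\{z\})$ is the
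subspace of $Q(D)$ where this row vanishes, so it is smaller. After $O(e)$ steps we reach $Q(D)=0$.
\end{proof}

Fix such a set $D$. Let $Z'$ be the complement of the base points of $V$, so that $|Z\setminus Z'|\leq\ell$, and let
$v_0\in V$ be nowhere zero on $Z'$. We identify the spaces $U^j$, $j\leq4$, with their restrictions to $Z'$; their elements
still have well defined values on $D$. Set
$$X_0=VT=T^2(-D),\qquad W_0=\{w\in F^{Z'}: wV\subset T\}.$$
The space $W_0$ plays the role of the functions with at most simple poles at $D$. It contains $1$, and it is contained in
$T/v_0$, so its nonzero elements have at most $\ell$ zeros.

\begin{lemma}\label{lem:K}
There is a subspace $K\subset U$ of codimension $O(e)$ such that $K^2/v_0\subset W_0$. In particular
$\dim W_0\geq2k-O(e)$.
\end{lemma}
\begin{proof}
The set $D$ is independent for $U^3$, and $VU\subset U^3(-D)$. Hence $\dim VU\leq k+O(e)$, and $VU/v_0U$ has dimension $O(e)$.
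Choose $v_1\in V$ for which the multiplication $U\to VU/v_0U$ has maximal rank, and let $K$ be its kernel.
Then $v_1K\subset v_0U$, and Lemma \ref{lem:flanders} gives $VK\subset v_0U+v_1U$. Therefore
$$VK^2\subset v_0UK+v_1KU\subset v_0T.$$
The last claim follows from Lemma \ref{lem:hopf}.
\end{proof}

The next lemma passes from estimates to exact equalities.

\begin{lemma}\label{lem:flat}
There are a subspace $W\subset W_0$ of codimension $O(e)$ containing $1$, an element $f\in W$, and an integer $d\leq|D|$
such that $WX_0=X_0+fX_0$ and
\begin{equation}\label{eq:flat}
\dim(X_0+fX_0)=\dim X_0+d,\qquad\dim(X_0+fX_0+f^2X_0)=\dim X_0+2d.
\end{equation}
\end{lemma}
\begin{proof}
For $w,w'\in W_0$ and $v,v'\in V$, the identity $(wv)(w'v')=(wv')(w'v)$ holds in $T^2$. Evaluating it at $z\in D$, we see that
the bilinear form $(w,v)\mapsto(wv)(z)$ has rank at most one. Write it as $\pi_z(w)\tau_z(v)$ with $\tau_z\neq0$; note that
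$\pi_z(1)=0$. If $\pi_z\neq0$, the rule $\tau_z(vy)=\tau_z(v)y(z)$, for $y\in T$, defines a linear form on $X_0$, since
\begin{equation}\label{eq:polar}
(wx)(z)=\pi_z(w)\tau_z(x)\qquad\mbox{for }w\in W_0,\ x\in X_0.
\end{equation}

Let $W$ be any subspace of $W_0$ containing $1$, and let $D_W$ be the set of $z\in D$ such that $\pi_z$ is nonzero on $W$.
For general $f\in W$ and $v\in V$, the element $fv$ has no zero on $D_W$, so $fvT$ maps onto $F^{D_W}$.
As $X_0=T^2(-D)$, it follows that
\begin{equation}\label{eq:XW}
WX_0=X_0+fX_0=T^2(-(D\setminus D_W)),\qquad WX_0/X_0=F^{D_W}.
\end{equation}

We apply this first to $W_0$, with a general element $f_0$. Put $X_1=W_0X_0$ and
$$N=\{y\in X_1:f_0y\in X_1\}/X_0\subset F^{D_{W_0}}.$$
The space $W_0X_1=X_1+f_0X_1$ has dimension $\dim X_1+|D_{W_0}|-\dim N$. By Lemmas \ref{lem:hopf} and \ref{lem:K},
$$\dim N\leq|D|-\dim W_0+1=O(e).$$
Choose a set $D'$ of $\dim N$ coordinates on which $N$ projects injectively, and let $W$ be the common kernel of the $\pi_z$
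with $z\in D'$. Take $f\in W$ general and $d=|D_W|$.

By \eqref{eq:XW}, it remains to prove that if $y$ and $fy$ both lie in $WX_0$, then $y\in X_0$.
Write $y=x+f_0x'$ with $x,x'\in X_0$. Then $f_0(fx')=fy-fx\in X_1$, so the class of $fx'$ belongs to $N$.
It vanishes on $D'$, hence it is zero. By \eqref{eq:polar} we get $\tau_z(x')=0$ for all $z\in D_W$.
So $y$ vanishes on $D_W$, and $y\in X_0$.
\end{proof}

\begin{prop}\label{prop:curve}
There are a smooth irreducible projective curve $\Gamma$, an effective divisor $H$ of degree at most $2k+O(e)$, a linear
embedding of $W$ in $H^0(\Oc_\Gamma(H))$, a subset $Z_0\subset Z'$ with $|Z\setminus Z_0|=O(\ell)$, and distinct points
$P_z\notin H$, for $z\in Z_0$, such that $w(z)=w(P_z)$ for all $w\in W$. A general element of $W$ has polar divisor $H$.
\end{prop}
\begin{proof}
Let $X^-=\{x\in X_0:fx\in X_0\}$, which has codimension $d$ in $X_0$. Let $\xi$ be a variable, and let $\Mc$ be the cokernel
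of the $F[\xi]$-linear map
$$F[\xi]\otimes X^-\longrightarrow F[\xi]\otimes X_0,\qquad x\longmapsto\xi\otimes x-1\otimes fx.$$
Lemma \ref{lem:hopf} gives $d\geq\dim W-1>0$, so $f$ is not constant. Hence the map stays injective at every value of $\xi$,
and $\Mc$ is a free $F[\xi]$-module. Let $\Mc_j\subset\Mc$ be the image of the elements of degree at most $j$ in $\xi$.
The relations show that
\begin{equation}\label{eq:Mj}
\dim\Mc_j\leq\dim X_0+jd.
\end{equation}
Substituting $f$ for $\xi$ defines a map $\ev:\Mc\to F^{Z'}$. By \eqref{eq:flat} and \eqref{eq:Mj}, it is injective on $\Mc_2$.

For $w\in W$ and $x\in X_0$, let $M_wx$ be the unique element of $\Mc_1$ with $\ev(M_wx)=wx$. If $x\in X^-$, then
$\xi M_wx-M_w(fx)$ lies in $\Mc_2$ and in the kernel of $\ev$, so it is zero. Thus $M_w$ extends to an $F[\xi]$-linear
endomorphism of $\Mc$, which sends $\Mc_j$ into $\Mc_{j+1}$. For the same reason $M_wM_{w'}x=M_{w'}M_wx$ for $x\in X_0$.
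So the $M_w$ generate a commutative algebra $R$, in which $M_1=1$ and $M_f=\xi$.

The algebra $R$ is finite and torsion free over $F[\xi]$. Hence all the irreducible components of its spectrum are curves.
They lie in the affine chart of $\Pj(W^*)$ where the coordinate $1\in W$ is nonzero. Since $\Mc$ is a faithful finite $R$-module
generated by $X_0$, a general $x\in X_0$ is nonzero in the fibre of $\Mc$ at the generic point of each component.
A polynomial of degree at most $j$ in the $M_w$ sends $x$ into $\Mc_j$, and if it kills $x$ then it vanishes on all the components.
By \eqref{eq:Mj}, the sum of the degrees of the components is at most $d\leq\dim W+O(e)$.

For $z\in Z'$, the linear form $x\mapsto\ev(x)(z)$ on $\Mc$ is nonzero, because $v_0^2\in X_0$. It is an eigenvector of the
transpose of each $M_w$, with eigenvalue $w(z)$. So the point $w\mapsto w(z)$ of $\Pj(W^*)$ lies on one of the components.

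A hyperplane of $\Pj(W^*)$ contains the images of at most $\ell$ elements of $Z'$. A reduced curve of degree at most
$(\dim W-1)/2$ lies in a hyperplane. Grouping the components of small degree, we can therefore cover all the degenerate
components by $O(1)$ hyperplanes, which account for $O(\ell)$ elements of $Z'$. So there is a nondegenerate component.
It is unique, because its degree is at least $\dim W-1>d/2$. Let $\Gamma$ be the normalization of its closure, and let $H$ be the
pullback of the hyperplane at infinity. For each remaining $z$, choose a point $P_z\in\Gamma$ above its image.

It remains to make the $P_z$ distinct. Fix a nonzero $u_0\in K$ and delete its zeros. The space
$K'=\{u\in K:u_0u/v_0\in W\}$ has codimension $O(e)$ in $U$, and the zero set of each of its elements is a union of fibres of
$z\mapsto P_z$. Suppose that $s$ elements must be deleted to make this map injective. A nonzero element of $K'$ that vanishes on
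the $\dim K'-1$ largest fibres has at least $\dim K'-1+\min\{s,\dim K'-1\}$ zeros. By (i) this forces $s=O(e)$.
\end{proof}

\section{Castelnuovo's Lemma with a linear error}\label{sec:cast}

In this section $h\geq1$ and $m$ are integers, with $m/h$ larger than a suitable absolute constant. We put
$k=\lfloor\sqrt{hm}\rfloor$. Thus $k/h$ and $m/k$ are large, while $mh/k=O(k)$ and $k^2/m=O(h)$.
We consider two subspaces $G,B\subset F^Z$ such that:
\begin{enumerate}[(a)]
\item $\dim G$ and $\dim B$ differ from $m$ by at most $h$, and $|Z|$ differs from $3m$ by at most $h$;
\item $G$ and $B$ have defect at most $h$;
\item $\sum_{z\in Z}a(z)b(z)b'(z)=0$ for all $a\in G$ and $b,b'\in B$.
\end{enumerate}
By (c), the spaces $GB$ and $B^2$ have dimension at most $2m+O(h)$. Each of them contains the product of $B$ by a function
with at most $h$ zeros. So Remark \ref{rem:defect} gives
\begin{equation}\label{eq:short}
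\dim(GB)(-S),\ \dim B^2(-S)\;\leq\;2m-|S|+O(h)\qquad\mbox{for }|S|\leq m.
\end{equation}

\begin{defn}
A \emph{model} of a subspace $B'\subset B$ on a subset $Y\subset Z$ consists of a smooth irreducible projective curve $\Gamma$,
a line bundle $\Lc$, an injective linear map $\beta:B'\to H^0(\Lc)$ whose image has no base points, and distinct points $P_z$
for $z\in Y$, with trivializations of $\Lc$ at these points, such that $\beta(b)(P_z)=b(z)$ for all $b\in B'$ and $z\in Y$.
The \emph{degree} of the model is $\deg\Lc$.
\end{defn}

\begin{rem}\label{rem:model}
Assume that $B'$ has codimension $O(k)$ in $B$ and that $\deg\Lc\leq m+O(k)$. By Clifford's theorem $\Lc$ is nonspecial, so the
genus of $\Gamma$ is $O(k)$. Moreover, the condition on base points can always be arranged. It suffices to subtract the base
divisor and to delete from $Y$ the base points of $B'$, of which there are $O(k)$.
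\end{rem}

We build a model of $B$ in three steps.

\begin{lemma}\label{lem:first}
Some subspace $B_1\subset B$ of codimension $O(k)$ has a model of degree at most $m+O(k)$ on a set of at least $2m-O(k)$ points.
\end{lemma}
\begin{proof}
Let $E$ be a set of $\dim G-k$ points independent for $G$, and put $U=G(-E)$. By \eqref{eq:short} we have
$\dim UB\leq m+k+O(h)$. Restrict all functions to the complement $Z_1$ of the base points of $U$. Then $|Z_1|=2m+k+O(h)$,
the restriction is injective on $B$, and $U$ has dimension $k$ and defect at most $h$.

Let $X\subset B$ and $\kappa$ be as in Lemma \ref{lem:petridis}. By Lemma \ref{lem:hopf},
$$\frac{k-1}{\dim X}\leq\kappa-1\leq\frac{k+O(h)}{\dim B}.$$
Hence $\dim X\geq m-O(k)$ and
\begin{equation}\label{eq:UX}
\dim U^jX\leq\dim X+jk+O(h)\qquad\mbox{for }j\leq4.
\end{equation}

We claim that each $\varphi\in U^4$ has either weight $O(k)$ or $O(k)$ zeros. Let $u\in U$ be a unit.
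By \eqref{eq:UX}, the space $X'=\{x\in X:\varphi x\in u^4X\}$ has codimension $O(k)$ in $B$. If $\varphi X'=0$, then $\varphi$ is
supported on the base points of $X'$, and its weight is $O(k)$. Otherwise some $\varphi x/u^4$ is a nonzero element of $B$, so
$\varphi$ has weight at least $m+k-O(h)$. This exceeds the number of zeros of any nonzero element of $B$, so multiplication by
$\varphi$ is injective on $B$. The zeros of $\varphi$ are then base points of the subspace $\varphi X'/u^4$, which has
codimension $O(k)$ in $B$. The claim follows.

By the claim, the elements of $U^4$ of weight $O(k)$ form a subspace. The union of their supports is the support of a general
one, so it has $O(k)$ points. After deleting these points, every nonzero element of $U^4$ has $O(k)$ zeros, and the same
holds for $U^j\subset U^4/u^{4-j}$. Lemma \ref{lem:hopf} and \eqref{eq:UX} now give $\dim U^j\leq jk+O(h)$ for $j\leq4$.
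So Section \ref{sec:curve} applies, with $e=O(h)$ and $\ell=O(k)$.

Let $v_0$, $W$, $\Gamma$, $H$ and $Z_0$ be as in that section, and restrict all functions to $Z_0$. Since
$|Z_0|\geq2m-O(k)$, the restriction is still injective on $B$. The space $X^+=U^2X/v_0$ contains $WX$, and hence $X$.
Choose $r=2k+O(h)$ that bounds both $\dim X^+/X$ and $\deg H$, and put $\theta=\lfloor(\dim X-1)/r\rfloor$.
Let $f\in W$ have polar divisor $H$. Imposing successively $fx\in X,\dots,f^\theta x\in X$ on $x\in X$ costs at most $r$ conditions
at each step. So there is a nonzero $x_0\in X$ with $f^ix_0\in X$ for all $i\leq\theta$.

On $\Gamma$, consider the space
$$\Lambda=W+fW+\dots+f^\theta W\subset H^0(\Lc),\qquad\Lc=\Oc_\Gamma((\theta+1)H).$$
We have $\deg\Lc\leq(\theta+1)r\leq m+O(k)$. The image of $f^iW$ modulo $H^0(\Oc_\Gamma(iH))$ has dimension $\dim W-1$, so
$$\dim\Lambda\geq(\theta+1)(\dim W-1)\geq\dim X\cdot\frac{2k-O(h)}{r}\geq m-O(k).$$
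Send $s\in\Lambda$ to the function $z\mapsto x_0(z)s(P_z)$, which belongs to $X^+$. An element of the kernel vanishes at
$m-O(k)$ distinct points of $\Gamma$, so the kernel has dimension $O(k)$. Hence the image meets $X$ in a subspace $B_1$ of
dimension at least $m-O(k)$. Let $\beta:B_1\to\Lambda$ be a linear lifting. The zeros of $x_0$ are base points of $B_1$, and at
the other points we absorb $x_0(z)$ in the trivialization. We conclude by Remark \ref{rem:model}.
\end{proof}

\begin{lemma}\label{lem:second}
The space $B_1$ has a model of degree at most $m+O(k)$ on a set $Y$ with $|Z\setminus Y|=O(k)$.
\end{lemma}
\begin{proof}
Take the model of Lemma \ref{lem:first}, and put $V=\beta(B_1)$ and $\delta=\deg\Lc$, so that $\delta=m+O(k)$.
Evaluation at any $z\in Z$ defines a linear form $\psi_z$ on $V\simeq B_1$. Let $|S|\leq m/2$. Evaluating at the
$2m-O(k)$ points of the model maps $V(-S)V$ into a restriction of $B^2(-S)$. The kernel has dimension $O(k)$, since $\Lc^2$ has
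degree $2m+O(k)$. By \eqref{eq:short} and Lemma \ref{lem:section},
$$\deg V(-S)\leq\dim V(-S)V-\dim V\leq\delta-|S|+O(k).$$
So Lemma \ref{lem:points} applies to $(\psi_z)_{z\in Z}$ with some $\epsilon=O(k)$.
\end{proof}

\begin{thm}\label{thm:model}
Under the assumptions {\rm(a)--(c)}, the space $B$ has a model of degree at most $m+O(k)$ on a set that contains all but
$O(k)$ points of $Z$.
\end{thm}
\begin{proof}
Take the model of Lemma \ref{lem:second}, put $V=\beta(B_1)$, and restrict all functions to $Y$. As $|Y|\geq3m-O(k)$, the space
$V^2\subset H^0(\Lc^2)$ embeds in $F^Y$. By Lemma \ref{lem:hopf} its image has codimension $O(k)$ in $B^2$.
Fix $b\in B$. There is then a subspace $V_b\subset V$ of codimension $O(k)$, and a linear map $v\mapsto s_v$ from $V_b$ to $V^2$,
such that
$$s_v(P_z)=b(z)v(P_z)\qquad\mbox{for all }z\in Y.$$

Suppose that two nonzero sections $v,v'\in V_b$ vanish at the same $\lfloor m/4\rfloor$ points $P_z$. Then the section
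$s_vv'-s_{v'}v$ of $\Lc^3$ vanishes at every $P_z$, and vanishes twice at these points. It has more than $\deg\Lc^3$ zeros,
so $s_v/v=s_{v'}/v'$. The same equality holds if $v$ and $v'$ vanish on two different sets of $\lfloor m/4\rfloor$ points $P_z$,
because a third nonzero element of $V_b$ vanishes on both sets. The space $V_b$ has a basis of such sections, dual to a maximal
independent set of evaluations.

Hence there is a rational section $\beta(b)$ of $\Lc$ with $s_v=\beta(b)v$ for all $v\in V_b$. Its poles are bounded by the base
divisor of $V_b$, which has degree $O(k)$, and $\beta(b)(P_z)=b(z)$ whenever $P_z$ is outside this divisor.

A rational section of $\Lc$ with $O(k)$ poles and $3m-O(k)$ zeros vanishes identically. It follows that $\beta$ is linear,
and it is injective by (b). The polar divisor of $\beta(b)$ for general $b$ bounds the poles for every $b$. Away from this divisor,
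the set of $z$ with $\beta(b)(P_z)\neq b(z)$ is also largest for general $b$. So it is enough to twist $\Lc$ by a divisor of degree
$O(k)$, to delete $O(k)$ points, and to apply Remark \ref{rem:model}.
\end{proof}

\section{Application to the corruption tolerance}\label{sec:appl}

Let $C\subset\F_q^Z$ be a $t$-strongly multiplicative code with $n$ players and gap $g$. Until the end of the proof of
Theorem \ref{thm:structure}, we assume that $t/(g+1)$ is larger than a suitable absolute constant. We take for $F$ an algebraic
closure of $\F_q$, and put
$$m=t+1,\qquad\Bt=C\otimes F,\qquad\Gt=(\Bt^2)^\perp.$$
Then $|Z|=3m-1+g$. The three spaces $\Gt,\Bt,\Bt$ are $t$-private, and the coordinates of a product of three words, one from each
space, add up to zero. We first show that this forces the hypotheses of Section \ref{sec:cast}, up to words of small weight.

\begin{lemma}\label{lem:position}
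Let $X$ be $\Gt$ or $\Bt$. Then:
\begin{enumerate}[(i)]
\item every word of $X$ has weight at most $2g+2$ or at least $2t-2g$;
\item the words of weight at most $2g+2$ form a subspace $X_{\rm s}$, supported on at most $2g+2$ players;
\item $m\leq\dim X/X_{\rm s}\leq m+g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in X$ with $x(0)\neq0$. If $x$ were nonzero at no more than $2t$ players, privacy of the other two spaces would give a
triple product supported exactly at $0$, which is impossible. So $x$ has at most $t+g$ zeros.

Let $S$ be a set of at most $t$ players, of rank $\rho$ for $X$. Take $x\in X(-S)$ with $x(0)\neq0$. By adding to $x$ an element of
$X(-(S\cup\{0\}))$, we can make it vanish at $\dim X-\rho-1$ players outside $S$. Therefore
\begin{equation}\label{eq:rank}
|S|+\dim X-\rho\leq m+g.
\end{equation}
In particular $\dim X\leq m+g$. No word is supported exactly at $0$, so evaluation at $0$ is a combination of at most $\dim X$
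evaluations at players. Privacy gives $\dim X\geq m$, and \eqref{eq:rank} yields $\rho\geq|S|-g$.

Now let $S\subset Z$ be the support of a word $x$ of $X$. The restrictions to $S$ of the other two spaces are orthogonal for the
nondegenerate form $\sum_{z\in S}x(z)y(z)y'(z)$. Hence
$$2\bigl(\min\{|S|-1,t\}-g\bigr)\leq|S|,$$
which proves (i). By (i), the words of small weight are closed under addition. The union of their supports is the support of a
general one, and it does not contain $0$, by the first paragraph. This proves (ii).

A word that vanishes at all the players outside the support of $X_{\rm s}$ belongs to $X_{\rm s}$, by (i). So the evaluations at
these players span the dual of $X/X_{\rm s}$, which contains evaluation at $0$. Privacy gives $\dim X/X_{\rm s}\geq m$.
\end{proof}

We can now prove the converse of the Chen--Cramer construction.

\begin{thm}\label{thm:structure}
There is an absolute constant $c$ with the following property. Let $C$ be a $t$-strongly multiplicative code over $\F_q$ with
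$n=3t+1+g$ players, where $t\geq c(g+1)$. Then there exist:
\begin{enumerate}[(i)]
\item a smooth, projective, geometrically irreducible curve $\Gamma$ over $\F_q$, of genus $\gamma\leq g$;
\item a line bundle $\Lc$ on $\Gamma$ of degree at most $t+g$, and an $\F_q$-linear map $\beta:C\to H^0(\Lc)$;
\item a set $Y\subset\{0,\dots,n\}$ with $|Y|\geq n+1-15(g-\gamma)$, and distinct points $P_z\in\Gamma(\F_q)$ for $z\in Y$;
\end{enumerate}
such that, in suitable trivializations of $\Lc$, we have $x(z)=\beta(x)(P_z)$ for all $x\in C$ and $z\in Y$.
In particular,
\begin{equation}\label{eq:count}
n+1\leq N_q(\gamma)+15(g-\gamma).
\end{equation}
\end{thm}
\begin{proof}
Choose complements $G$ of $\Gt_{\rm s}$ in $\Gt$ and $B$ of $\Bt_{\rm s}$ in $\Bt$. By Lemma \ref{lem:position}, they satisfy the
assumptions of Section \ref{sec:cast} with $h=3g+2$. If $|S|\leq m$, no nonzero word of $G$ is supported on $S$.
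Since $\Bt^2(-S)$ is orthogonal to $G\oplus F^S$, we get
\begin{equation}\label{eq:sharp}
\dim\Bt^2(-S)\leq2m-1+g-|S|\qquad\mbox{for }|S|\leq m.
\end{equation}

Take the model of $B$ given by Theorem \ref{thm:model}, with genus $\gamma$ and degree $\delta$, and extend $\beta$ by zero on
$\Bt_{\rm s}$. Put $V=\beta(B)\simeq\Bt/\Bt_{\rm s}$, so that $\dim V\geq m$. A relation $\sum b_ib_i'=0$ in $\Bt^2$ gives a section
$\sum\beta(b_i)\beta(b_i')$ of $\Lc^2$ with $3m-O(k)$ zeros, which must vanish. So $\beta$ induces a surjection $\Bt^2\to V^2$.

The bundle $\Lc$ is nonspecial, so $\delta\geq\dim V-1+\gamma$. By Lemma \ref{lem:section} and \eqref{eq:sharp},
\begin{equation}\label{eq:chain}
2m-1+\gamma\leq\dim V+\delta\leq\dim V^2\leq\dim\Bt^2\leq2m-1+g.
\end{equation}
Hence $\epsilon=g-\gamma$ is nonnegative, $\delta\leq t+g$, and $\dim V\geq\delta+1-\gamma-\epsilon$.

For $z\in Z$, let $\psi_z$ be the linear form on $V\simeq B$ given by evaluation at $z$. For $|S|\leq m/2$,
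Lemma \ref{lem:section}, \eqref{eq:sharp} and \eqref{eq:chain} give
\begin{equation}\label{eq:degS}
\deg V(-S)\leq2m-1+g-|S|-\dim V\leq\delta-|S|+\epsilon.
\end{equation}
By Lemma \ref{lem:points}, all but at most $12\epsilon$ of the $\psi_z$ are nonzero multiples of evaluations at distinct
points $P_z$.

Let $\Sigma$ be the support of a general word $x\in\Bt_{\rm s}$. The space $xB$ has dimension $\rho(\Sigma)$, and it lies in the
kernel of $\Bt^2\to V^2$. So $\rho(\Sigma)\leq\epsilon$ by \eqref{eq:chain}, and the first claim of Lemma \ref{lem:points} gives
$|\Sigma|\leq3\epsilon$. Deleting $\Sigma$ as well, we obtain a set $Y$ that omits at most $15\epsilon$ coordinates, on which
$x(z)=\beta(x)(P_z)$ for all $x\in\Bt$.

It remains to descend to $\F_q$. The Frobenius automorphism $\sigma$ of $F/\F_q$ preserves $\Bt$ and $\Bt_{\rm s}$, so $V$ is defined
over $\F_q$. Let $\overline\Gamma$ be the image of $\Gamma$ in $\Pj(V^*)$. It is nondegenerate, so its degree is at least
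$\dim V-1>\delta/2$. Hence $\Gamma$ is its normalization.

If $[\psi]\in\overline\Gamma$, then the bilinear form $\psi(b)\psi(b')$ on $\Bt$ factors through $\Bt^2$. Since $C$ is defined over
$\F_q$, the same is true for the points of $\sigma(\overline\Gamma)$. Suppose that $\sigma(\overline\Gamma)\neq\overline\Gamma$, and
choose $12\epsilon+1$ linearly independent points of $\sigma(\overline\Gamma)\setminus\overline\Gamma$. They give independent linear forms
on $\Bt^2$. Thus $\dim V(-S)V\leq\dim\Bt^2-|S|$ for every set $S$ of these points, and \eqref{eq:degS} holds for this family too.
By Lemma \ref{lem:points} one of the points lies on $\overline\Gamma$, which is a contradiction.

So $\overline\Gamma$ is defined over $\F_q$, and with it $\Gamma$, $\Lc$ and $\beta$. For $z\in Y$ the point $[\psi_z]$ is rational,
because $z\notin\Sigma$. For the indices kept in the proof of Lemma \ref{lem:points}, the base divisor of $\ker\psi_z$ is the single
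point $P_z$. Hence $P_z$ is the only point of $\Gamma$ above $[\psi_z]$, and it is rational.
\end{proof}

\subsection{The bounds}
The inequality \eqref{eq:count} carries estimates for curves over to secret sharing.

\begin{thm}\label{thm:tau}
There is an absolute constant $q_0$ such that, for every prime power $q\geq q_0$,
$$1-\frac4{A(q)}\leq\widehat\tau(q)\leq1-\frac1{A(q)}.$$
Moreover, every $t$-strongly multiplicative code over $\F_q$ with $n$ players satisfies
\begin{equation}\label{eq:finite}
3t+1\leq n-\frac{n-q}{2\sqrt q}.
\end{equation}
\end{thm}
\begin{proof}
By Remark \ref{rem:ihara}, we can choose $q_0$ so that $\sqrt q\geq A(q)\geq\max\{15,3c+1\}$ for $q\geq q_0$.
Consider a code with gap $g$. If $t<c(g+1)$, then $n\leq(3c+1)(g+1)$. Otherwise \eqref{eq:count} holds for some $\gamma\leq g$.
In both cases, using Weil's bound in the second, we get $n\leq q+2g\sqrt q$. This is \eqref{eq:finite}.

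Now fix $a>A(q)$, and choose $b\geq0$ such that $N_q(\gamma)\leq a\gamma+b$ for all $\gamma$. The same two cases give
$n\leq a(g+1)+b$. Since $3t/(n-1)=1-g/(n-1)$, it follows that $\widehat\tau(q)\leq1-1/a$, and we let $a$ tend to $A(q)$.
The lower bound is Proposition \ref{prop:CC}.
\end{proof}

\begin{coro}
For small $\eta>0$, the least prime power $q$ with $\widehat\tau(q)\geq1-\eta$ satisfies
$\log_2q=2\log_2(1/\eta)+O(1)$.
\end{coro}
\begin{proof}
Extending the field does not decrease $\widehat\tau$, so $\widehat\tau(q)<1$ also for the finitely many $q<q_0$.
Hence, for small $\eta$, the inequality $\widehat\tau(q)\geq1-\eta$ implies $q\geq q_0$, and then $\sqrt q-1\geq A(q)\geq1/\eta$.
Conversely, it holds for the least power $q$ of $4$ with $\sqrt q-1\geq4/\eta$.
\end{proof}

\subsection{Examples}
We close with an example on the exceptional coordinates and two cases of Theorem \ref{thm:tau}.

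\smallskip
\noindent\textit{A scheme with exceptional players.}
Take Shamir's scheme with $3t+1\leq q$ players, and add $g$ players who receive independent random elements of $\F_q$.
The new scheme is $t$-strongly multiplicative and has gap $g$. Each new player is the support of a word of weight one.
A nonzero section of a line bundle of degree at most $t+g$ cannot vanish at all but one of the points $P_z$.
So these $g$ players lie outside the set $Y$ of Theorem \ref{thm:structure}, and a number of deletions proportional to $g$
cannot be avoided.

\smallskip
\noindent\textit{Square fields and prime fields.}
For every square $q\geq q_0$ we obtain
$$\frac1{\sqrt q-1}\leq1-\widehat\tau(q)\leq\frac4{\sqrt q-1}.$$
For large primes $p$, the quantity $1/(1-\widehat\tau(p))$ lies between $A(p)/4$ and $A(p)$. Thus a construction of ideal linear
schemes with $1-\widehat\tau(p)=o(1/\log p)$, by any method, exists if and only if $A(p)/\log p$ tends to infinity.

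\end{document}
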